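\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}{Question}
\newtheorem{prob}[que]{Problem}

\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\mcA}{\mathcal{A}}
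\newcommand{\mcQ}{\mathcal{Q}}
\title{The number of perfect groups up to a specified order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\perf(n)$ be the number of isomorphism classes of perfect groups of order at most $n$. Holt showed in 1989 that $\log_2\perf(n)/(\log_2 n)^3$ lies asymptotically between $1/108$ and $1/48$. We show that it tends to $1/108$, and go on to obtain an asymptotic formula for $\perf(n)$ itself. The formula comes from a structure theorem: in almost every finite perfect group, the centre is an elementary abelian $2$-group and the central quotient is the semidirect product of $\SL_2(4)$ with a direct sum of copies of its natural module.
\end{abstract}

\section{Introduction}

The enumeration of finite groups is dominated by the prime $2$. Write $\ell=\log n$, where all logarithms are to base $2$. By the work of Higman (\cite{Hig}) and Sims (\cite{Sim}) on $p$-groups, together with Pyber's bound on the number of groups with given Sylow subgroups (\cite{Pyb}), there are $2^{(2/27+o(1))\ell^3}$ groups of order at most $n$. (The book \cite{BNV} covers these results.) Recently Su and Xia (\cite{SX}) and Li and Qiao (\cite{LQ}) proved that almost all of these groups are $2$-groups of class two.

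Every finite group is an extension of a perfect group by a soluble one, so perfect groups are the natural starting point for constructing the insoluble groups. They were tabulated by Holt and Plesken (\cite{HP}), and Hulpke (\cite{Hul}) has extended the tables to order $2\cdot10^6$. For the number $\perf(n)$ of perfect groups of order at most $n$, Holt (\cite{Hol}) proved that
\[ \frac{\ell^3}{108}-O(\ell^2)\ \le\ \log\perf(n)\ \le\ \frac{\ell^3}{48}+O(\ell^2). \]
We know of no later improvement to either constant. The theorems on almost all groups do not help here, since the perfect groups fit well inside their error terms. This leaves the following.

\begin{prob}\label{growth}Close the gap between Holt's bounds, and determine the asymptotic behaviour of $\perf(n)$.\end{prob}

\begin{que}\label{typical}What is the structure of a typical finite perfect group?\end{que}

We settle both. Groups are finite and are counted up to isomorphism. Throughout, $K=\SL_2(4)\cong\Alt(5)$, and $U=\bF_4^2$ is its natural module, regarded as having dimension $4$ over $\bF_2$. We set $m=\lfloor\log(n/60)\rfloor$.

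\begin{defn}Let $Q_r=U^r\rtimes K$. A perfect group $G$ is \emph{standard of type $(r,z)$} if $\rZ(G)$ is elementary abelian of order $2^z$ and $G/\rZ(G)\cong Q_r$.\end{defn}

\begin{thm}\label{structthm}Almost all perfect groups of order at most $n$ are standard groups of order exactly $60\cdot2^m$. The proportion of exceptions is $2^{-m^2/36+O(m)}$.\end{thm}

\begin{thm}\label{asympthm}Let $\psi(r,z)=z(r^2+r+1-z)-2r^2-2r-1$. As $n\to\infty$,
\[ \perf(n)\ \sim\ \gamma\sum_{m+2\,\le\,6r\,\le\,m+8}2^{\psi(r,\,m-4r)},\qquad\text{where }\ \gamma=\prod_{i\ge1}\frac1{(1-2^{-i})(1-4^{-i})}. \]
The sum is over integers $r$; it has two terms if $m\equiv4\pmod 6$, and one term otherwise.\end{thm}

\begin{cor}\label{holtcor}We have $\log\perf(n)=m^3/108-m^2/9+O(m)$. In particular, $\log\perf(n)=\ell^3/108+O(\ell^2)$.\end{cor}

The first step, which already identifies the constant $1/108$, shows that only two kinds of chief factor matter.

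\begin{defn}Let $G$ be a perfect group of order at most $n$. A \emph{natural module} for $G$ is one obtained from $U$ through an epimorphism $G\to K$. In a chief series of $G$, let $z$ be the number of factors of order $2$, and let $k$ be the largest multiplicity of any one natural module (zero if there is none). The \emph{defect} of $G$ relative to $n$ is $\ell-4k-z$.\end{defn}

\begin{thm}\label{defectthm}Uniformly in $y\ge0$, the number of perfect groups of order at most $n$ and defect at least $y$ is at most $2^{\ell^3/108-y\ell^2/3000+O(\ell^2)}$.\end{thm}

The method resembles, and in one step of Lemma~\ref{centrelem} adapts, the extension theory that Reid (\cite{Rei}) uses to count profinite groups with a specified Sylow subgroup. There a group $G$ with a normal pro-$p$ subgroup $P$ is rebuilt from $G/P$ one layer at a time. The action on $P/\Phi(P)$ determines every layer as a module, so only a cohomology class remains to be chosen at each stage, and this is controlled by the given Sylow subgroup. Here no Sylow subgroup is given, and instead we estimate the number of available classes, using the fact that a perfect group has no quotient of order $p$. In Section~\ref{extsec} we do this along a chief series. In Section~\ref{defsec} we do it along the lower exponent-$2$ central series of a normal subgroup with few generators.

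Several other ideas are borrowed. Cohomological estimates for Problem~\ref{growth}, and lower bounds from $2$-groups extended by $\Alt(5)$, go back to Holt. The use of a subgroup with few generators that accounts for the lower layers of a $p$-group is due to Sims. Counting groups as orbits on subspaces is due to Higman, and the strategy of showing that most such orbits are regular appears in Helleloid and Martin (\cite{HM}). Theorems~\ref{structthm} and~\ref{asympthm} are analogues of results in \cite{SX} and \cite{LQ}, which we do not use. We do use the classification of finite simple groups, through Theorem~\ref{cfsg}.

\section{Preliminaries}

We take $n$ to be large. `Bounded' means bounded by an absolute constant, and $c$ denotes a positive absolute constant that may change from line to line. Write $\|X\|=\log|X|$, and write $d(G)$ for the least number of generators of $G$, so that $d(G)\le\|G\|$. For an $\bF_pG$-module $L$, put $h^i(G,L)=\dim\rH^i(G,L)$. Dimensions and tensor products are over $\bF_p$ unless stated otherwise.

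Our reference for cohomology is \cite{Bro}. If $N\unlhd G$, the Lyndon--Hochschild--Serre spectral sequence gives
\begin{align}
h^1(G,L)&\le h^1(G/N,L^N)+\dim\rH^1(N,L)^G,\label{lhs1}\\
h^2(G,L)&\le h^2(G/N,L^N)+h^1(G/N,\rH^1(N,L))+\dim\rH^2(N,L)^G.\label{lhs2}
\end{align}
Suppose $N$ acts trivially on $L$. Then the last term of \eqref{lhs1} is $\dim\Hom_G(N,L)$, which is at most the sum of $\dim\Hom_G(X,L)$ over the chief factors $X$ of $G$ in $N$. If moreover $N$ is an elementary abelian $p$-group, then by the universal coefficient theorem
\begin{equation}\label{uct}\dim\rH^2(N,L)^G\le\dim N\dim L+\dim\Hom_G(\Lambda^2N,L).\end{equation}
We also use freely that $h^1(G,L)\le d(G)\dim L$, that inflation is injective in degree $1$, and that the orders of $\rH^i(G,L)$ and $\rZ^1(G,L)$ are submultiplicative along a composition series of $L$.

\begin{thm}\label{cfsg}Let $T$ be a non-abelian finite simple group and let $p$ be a prime.
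\begin{enumerate}[(i)]
\item Both $T$ and its Schur multiplier are $2$-generated, and there are at most two simple groups of order $|T|$.
\item {\rm(Guralnick, Kantor, Kassabov, Lubotzky \cite{GKKL})} We have $h^2(T,L)=O(\dim L)$ for every $\bF_pT$-module $L$, with an absolute implied constant.
\item {\rm(Lucchini, Menegazzo, Morigi \cite{LMM})} There is a constant $c_p$ such that $d(G)\le c_p\,a/\sqrt{\log a}$ for every irreducible subgroup $G$ of $\GL_a(p)$ with $a\ge2$.
\end{enumerate}\end{thm}

Part (i) consists of standard consequences of the classification.

\begin{lem}\label{nofix}Let $|G|\le n$, let $N$ be a minimal normal subgroup of $G$, and let $L$ be an $\bF_pG$-module that is semisimple over $N$, with $L^N=0$. Then $h^1(G,L)\le2\dim L$ and $h^2(G,L)=O(\ell\dim L)$.\end{lem}

\begin{proof}We may assume $L\ne0$. If $N$ is abelian then it is a $p'$-group, and both cohomology groups vanish. Otherwise, for each irreducible $N$-summand $L_0$ of $L$, choose a simple factor $T$ of $N$ with $L_0^T=0$. Applying \eqref{lhs1} and \eqref{lhs2} to $T\unlhd N$ and using Theorem~\ref{cfsg}, we get $h^1(N,L_0)\le2\dim L_0$ and $h^2(N,L_0)=O(\ell\dim L_0)$. Now apply \eqref{lhs1} and \eqref{lhs2} to $N\unlhd G$.\end{proof}

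\begin{lem}\label{klem}
\begin{enumerate}[(i)]
\item Let $q\ge4$ be a power of $2$, and let $X$ be the natural module for $\SL_2(q)$, regarded over $\bF_2$. Then $\Hom_{\SL_2(q)}(X\otimes X,X)=0$.
\item If $X,Y,M$ are irreducible $\bF_2K$-modules, then $\dim\Hom_K(X\otimes Y,M)\le2$. The module $U$ is self-dual and occurs exactly once as a composition factor of $U\otimes U$.
\item We have $h^1(K,U)=2$, $h^2(K,U)=0$ and $h^2(K,\bF_2)=1$.
\end{enumerate}\end{lem}

\begin{proof}(i) Over the algebraic closure, $X$ is a sum of Frobenius twists of the self-dual module of dimension $2$. We must show that a tensor product of three twists has no fixed vector. If two of them differ, their product is irreducible of dimension $4$ by Steinberg's tensor product theorem, and the claim follows. If all are equal, an element of order $q+1$ has eigenvalues $\zeta^{\pm1},\zeta^{\pm3}$ on the product, where $\zeta$ has order $q+1\ge5$.

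(ii) The irreducible modules are $\bF_2$, $U$ and the Steinberg module $\St$. All are self-dual, and their endomorphism fields have order at most $4$; this deals with triples involving $\bF_2$. On elements of order $1,3,5$, the Brauer characters of $U$ and $\St$ are $(4,-2,-1)$ and $(4,1,-1)$. So $U\otimes U$ has composition factors $\bF_2$, $U$, $\St$ with multiplicities $4,1,2$. As $\St$ is projective, inner products show that $\Hom_K(X\otimes Y,\St)$ has dimension $2,0,1$ for $(X,Y)=(U,U),(U,\St),(\St,\St)$ respectively. The remaining triple is covered by (i).

(iii) The last equality holds because the Schur multiplier of $K$ has order $2$. Let $S\cong\bF_4$ be the upper unitriangular $2$-Sylow subgroup, and let $t=\mathrm{diag}(\omega,\omega^{-1})$ have order $3$. Distinct conjugates of $S$ meet trivially, so restriction identifies $\rH^i(K,U)$ with $\rH^i(S,U)^t$ for $i>0$. Now $\rH^*(S,\bF_4)=\bF_4[a,b]$, where $a$ and $b$ are the homomorphisms $x\mapsto x$ and $x\mapsto x^2$. The connecting map of $0\to\bF_4e_1\to U\to\bF_4\to0$ is multiplication by $a$. Hence $\rH^i(S,U)$ is the $\bF_4$-line spanned by $b^ie_1$, on which $t$ acts as $\omega^{1-i}$.\end{proof}

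\begin{defn}An irreducible $\bF_pG$-module has \emph{type $(a,e)$} if its endomorphism field has order $p^e$ and it has dimension $a$ over that field. For irreducible $\bF_pG$-modules $X,Y,M$, put $\mu(X,Y,M)=\|\Hom_G(X\otimes Y,M)\|$.\end{defn}

\begin{lem}\label{triple}Let $G$ be perfect and let $X,Y,M$ be irreducible $\bF_pG$-modules.
\begin{enumerate}[(i)]
\item If $p$ is odd and the modules are not all trivial, then $\mu(X,Y,M)\le\|X\|\|Y\|\|M\|/20$.
\item If $p=2$ and none of the modules is trivial, then $\mu(X,Y,M)\le\|X\|\|Y\|\|M\|/24$.
\end{enumerate}\end{lem}

\begin{proof}We are counting invariant trilinear forms on $X\times Y\times M^*$, so up to duality the three modules play the same role. A semisimple quotient of $X\otimes Y$ contains at most $\dim X\dim Y/\dim M$ copies of $M$. Hence, if any of the modules has type $(a,e)$, then
\begin{equation}\label{crude}\mu(X,Y,M)\le\frac{\|X\|\|Y\|\|M\|}{a^2e(\log p)^2}.\end{equation}
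A non-trivial module has $a\ge2$, and has $a^2e\ge8$ if $p\le3$, since $\GL_2(2)$ and $\GL_2(3)$ are soluble. As $8(\log3)^2>20$ and $4(\log5)^2>20$, this proves (i).

For (ii), we may assume $a^2e<24$ for each of the three modules. By Dickson's theorem (\cite{Hup}, II.8.27) and the subgroup lists for $\mathrm{PSL}_3(4)$ and $\GL_4(2)\cong\Alt(8)$ in \cite{Atl}, the group induced on such a module is as follows:
\[\begin{array}{c|c|c|c}
(2,e),\ 2\le e\le5&(3,1)&(3,2)&(4,1)\\ \hline
\SL_2(2^e)&\SL_3(2)&3.\Alt(6)\text{ or }\SL_3(4)&\Alt(j),\ 5\le j\le8.
\end{array}\]
All these groups are quasisimple, so each kernel lies in a unique maximal normal subgroup of $G$. Suppose that one of these three maximal normal subgroups, say $N$ belonging to $M$, differs from the other two. Then $\rC_G(X)$ and $\rC_G(Y)$ both map onto $G/N$, and so does their commutator. This commutator acts trivially on $X\otimes Y$ and has no fixed vector in $M$, so $\mu=0$. We may therefore assume that all three modules determine the same simple quotient $T=G/N$. There are four cases.

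If all the modules have $a=2$, then $\mu=0$ by Lemma~\ref{klem} (i).

If all have dimension $4$, restrict to a subgroup $\Alt(5)$ of $T$. Elements of order $5$ act irreducibly on $\bF_2^4$, so $\mu\le2<64/24$ by Lemma~\ref{klem} (ii).

If $T=\SL_3(2)$, let $B$ be the stabiliser in $T$ of a non-zero vector of $Y$. Evaluation at this vector embeds $\Hom_G(X\otimes Y,M)$ in $\Hom_B(X,M)$. Over $B$, both $X$ and $M$ are uniserial with absolutely irreducible factors of dimensions $1$ and $2$. So $\mu\le1<27/24$.

Finally suppose that $X$, say, has type $(3,2)$, so that the others have $a\in\{3,4\}$. Decompose the modules over the algebraic closure into constituents $X_i,Y_j,M_h$. We claim that $\Hom_G(X_i\otimes Y_j,M_h)$ has dimension at most $2/27$ of the product of the three dimensions. If some constituent has dimension $4$, the argument for \eqref{crude} gives $1/16$. Otherwise the claim can fail only if $X_i\otimes Y_j\cong M_h^3$. But a $2$-element of $G$ mapping to an involution of $T$ has five Jordan blocks on the left and six on the right. This proves the claim. Now $N$ acts by scalars on every constituent, and by different characters on $X_1$ and $X_2$. So for each $j$ and $h$ at most one of the two values of $i$ contributes, giving $\mu\le\|X\|\|Y\|\|M\|/27$.\end{proof}

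\section{Extension theory}\label{extsec}

\begin{defn}Fix a chief series of $G$. For a factor $M=N/N_0$ of the series, write $G_M=G/N$. The \emph{cost} of $M$ is $\log|\rH^2(G_M,M)|$ if $M$ is abelian, and $\log|\Hom(G_M,\Out(M))|$ otherwise.\end{defn}

\begin{lem}\label{count}
\begin{enumerate}[(i)]
\item Let $\mcQ$ be a finite class of groups and let $\beta\ge0$. At most $|\mcQ|2^{\beta+O(\ell^2)}$ groups $G$ of order at most $n$ have a chief series through a subgroup $N$ such that $G/N\in\mcQ$ and the factors in $N$ have total cost at most $\beta$.
\item At most $2^{O(\ell^2)}$ groups of order at most $n$ contain a given group as a normal subgroup of bounded index. The same bound holds for the number with an abelian normal $2$-subgroup of bounded index.
\end{enumerate}\end{lem}

\begin{proof}(i) We construct a group at random, making all choices uniformly. Choose a member of $\mcQ$ and a number of steps between $0$ and $\ell$. At each step choose $M$ from among the irreducible modules for the current group over fields $\bF_p$ with $p\le n$, and the non-abelian characteristically simple groups of order at most $n$. Then extend the current group by $M$, choosing a class in $\rH^2$ or a homomorphism to $\Out(M)$ as appropriate; in both cases this determines the extension. Stop early if the order exceeds $n$. There are $O(n^2)$ choices for $M$ at each step, so each group in the statement arises with probability at least $|\mcQ|^{-1}2^{-\beta-O(\ell^2)}$. These probabilities sum to at most $1$.

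(ii) An extension of $N$ by a group of bounded order is determined by that group, boundedly many automorphisms of $N$ and boundedly many elements of $N$. Moreover $|\Aut(N)|\le2^{\ell^2}$, and there are $O(n)$ abelian $2$-groups of order at most $n$.\end{proof}

\begin{lem}\label{pair}Let $G$ be any group of order at most $n$, with a fixed chief series, and let $M$ be an irreducible $\bF_pG$-module. Then
\[ h^2(G,M)\le\sum_Yh^1(G_Y,\Hom(Y,M))+O(\ell\dim M), \]
where $Y=N/N_0$ runs over the factors of the series such that $Y$ is a $p$-group and $N$ acts trivially on $M$.\end{lem}

\begin{proof}Remove the factors $Y$ in turn from the bottom, applying \eqref{lhs2}, for as long as they act trivially on $M$. An abelian $p'$-factor contributes nothing. A non-abelian factor has $\rH^1(Y,M)=0$, and $h^2(Y,M)\le2\|Y\|\dim M$ by Theorem~\ref{cfsg} (i). A $p$-factor contributes the displayed term and the term \eqref{uct}. The latter is at most $2\dim Y\dim M$, since $\Hom_G(\Lambda^2Y,M)$ embeds in $\Hom_G(Y,\Hom(Y,M))$ and $Y$ is irreducible. If we reach a factor that acts non-trivially on $M$, then by Clifford's theorem and Lemma~\ref{nofix}, what remains is $O(\ell\dim M)$.\end{proof}

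For the rest of this section, $G$ is perfect of order at most $n$ and defect $y$, with a fixed chief series. If $k>0$, choose a natural module of multiplicity $k$ and call it $U$. Chief factors isomorphic to neither $U$ nor $\bF_2$ are \emph{exceptional}; the sum of $\|X\|$ over these is at most $y$. Chief factors of prime order are central, as $G$ is perfect.

\begin{defn}Let $\tau(G)$ be the sum of $\mu(X,Y,M)$ over the triples of abelian chief factors of the same characteristic with $X$ above $Y$ above $M$, omitting those in which $X$ is central and $Y\cong M$ has prime order or order $8$.\end{defn}

\begin{prop}\label{costprop}The total cost of the chief factors of $G$ is at most $\tau(G)+O(\ell^2)+o(\ell^2)y$.\end{prop}

\begin{proof}A non-abelian factor $M=T^a$ has $|\Out(M)|\le|T|^{2a}a!$. So these factors cost $O(y\ell\log\ell)$ altogether. To each abelian factor $M$, apply Lemma~\ref{pair} in $G_M$. The error terms add $O(\ell^2)$ to the total cost.

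Consider a term of the sum, and put $L=\Hom(Y,M)$ and $C=\rC_G(Y)\cap\rC_G(M)$. By \eqref{lhs1},
\begin{equation}\label{h1est}\|\rH^1(G_Y,L)\|\le\|\rH^1(G/C,L)\|+\sum_X\mu(X,Y,M),\end{equation}
where $X$ runs over the $p$-factors above $Y$. If $Y\cong M$ has prime order or order $8$, it is absolutely irreducible of dimension prime to $p$, so $L=\bF_p\oplus L_0$ with $L_0^G=0$. Since $\rH^1(G_Y,\bF_p)=0$, we may then apply \eqref{lhs1} to $L_0$ instead, and drop the central factors $X$ from \eqref{h1est}. So the sums in \eqref{h1est} add up to at most $\tau(G)$.

The first term on the right of \eqref{h1est} is bounded if neither $Y$ nor $M$ is exceptional. It therefore suffices to show that this term is always at most $o(\ell)\|Y\|\|M\|$. If $\rC_G(Y)\ne\rC_G(M)$, some minimal normal subgroup of $G/C$ acts trivially on exactly one of $Y$ and $M$, and Lemma~\ref{nofix} gives the bound $2\|Y\|\|M\|$. Otherwise $G/C$ is an irreducible linear group of degree at most $\ell$ over $\bF_p$, and the term is at most $\|Y\|\|M\|\,d(G/C)/\log p$. Given $\epsilon>0$, we have $d(G/C)/\log p\le\epsilon\ell$ trivially if $\log p\ge1/\epsilon$. For the finitely many other primes the same holds for large $\ell$, by Theorem~\ref{cfsg} (iii).\end{proof}

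\begin{prop}\label{tauprop}We have $\tau(G)\le\ell^3/108-y\ell^2/2700$.\end{prop}

\begin{proof}Let $\tau_2$ be the contribution of characteristic $2$. Let $w$ be the total dimension of the non-central abelian chief factors of that characteristic. Put $\theta=4k/w$, or $\theta=1$ if $w=0$. Triples with two or three central members contribute nothing.

Fix one central factor, and consider the triples consisting of it and two non-central factors. These two must be isomorphic or dual in order to contribute. So divide the non-central factors into classes under isomorphism and duality. A class of type $(a,e)$ and total dimension $w_i$ has $w_i/(ae)$ members, and each pair contributes at most $e$. The class thus contributes at most $w_i^2/(2a^2e)$. This equals $w_i^2/16$ for a natural module, and is at most $w_i^2/24$ for every other type except $(3,1)$.

Consider a class $\{X,X^*\}$ of type $(3,1)$; here $X\not\cong X^*$. Because of the omitted triples, a pair contributes only if it consists of dual factors above the fixed one, or of isomorphic factors on opposite sides of it. These pairs form a bipartite graph, one part of which consists of the copies of $X$ above and the copies of $X^*$ below. The class therefore contributes at most $(w_i/3)^2/4\le w_i^2/24$.

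If $\theta\le2/3$, every class contributes at most $w_iw/24$, for a total of at most $w^2/24$. If $\theta>2/3$, the total is at most $(\theta^2+(1-\theta)^2)w^2/16$, and
\[3(\theta^2+(1-\theta)^2)=3-6\theta(1-\theta)\le3-3(1-\theta)\le2+\theta^3.\]
In either case the fixed central factor accounts for at most $(2+\theta^3)w^2/48$.

By Lemmas~\ref{triple} (ii) and~\ref{klem} (i), the triples with no central member contribute at most $(w^3-(4k)^3)/(6\cdot24)$. Hence
\[ \tau_2\le\theta^3\,\frac{zw^2}{16}+(1-\theta^3)\Bigl(\frac{zw^2}{24}+\frac{w^3}{144}\Bigr). \]
Let $\lambda=w+z$. For fixed $\lambda$, the maximum of $zw^2/16$ is $\lambda^3/108$, at $w=2\lambda/3$. The maximum of the last bracket is $2\lambda^3/225=\lambda^3/108-\lambda^3/2700$, at $w=4\lambda/5$. Since $(1-\theta^3)\lambda\ge w-4k$, we obtain $\tau_2\le\lambda^3/108-(w-4k)\lambda^2/2700$.

Let $v=\ell-\lambda$, so that $y=(w-4k)+v$. By Lemma~\ref{triple} (i), the odd characteristics contribute at most $v^3/120$. Therefore
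\[ 2700\Bigl(\frac{\ell^3}{108}-\tau(G)\Bigr)\ge(w-4k)\lambda^2+3\lambda^2v+3\lambda v^2+v^3\ge y\ell^2, \]
where the last step uses $w-4k\le\lambda$.\end{proof}

\begin{proof}[Proof of Theorem~\ref{defectthm}]Combine Propositions~\ref{costprop} and~\ref{tauprop} with Lemma~\ref{count} (i), taking $N=G$.\end{proof}

\section{Perfect groups of bounded defect}\label{defsec}

Call a class of groups of order at most $n$ \emph{negligible} if it has $O(2^{\ell^3/108-\ell^2})$ members. Our aim in this section is the following.

\begin{prop}\label{nearprop}Outside a negligible class, every perfect group $G$ of order at most $n$ has an elementary abelian normal $2$-subgroup $A=A_1\times A_2$ with these properties:
\begin{enumerate}[(i)]
\item $G/A=U^r\rtimes G_0$, where $G_0$ has bounded order and acts through an epimorphism onto $K$, and $U^r$ acts trivially on $A$;
\item $A_2$ is central, while $A_1$ is normal of bounded order and either is trivial or contains a non-central chief factor;
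\item $r\sim\ell/6$ and $\dim A_2\sim\ell/3$.
\end{enumerate}\end{prop}

We discard finitely many negligible classes in succession, and $G$ denotes a perfect group of order at most $n$ that has survived so far. Constants obtained at one stage count as absolute at later stages. The usual argument is this: if at most $2^{\ell^3/108-ct\ell^2+O(\ell^2)}$ groups have a given value of an integer parameter $t\ge0$, then we may assume that $t$ is bounded. When counting we may fix parameters such as $k$ and $z$, since they take only $O(\ell)$ values each.

By Theorem~\ref{defectthm}, we may assume that $G$ has bounded defect. There are then boundedly many exceptional chief factors, each of bounded order, so $\tau(G)\le k^2z+O(\ell^2)$ by Lemma~\ref{klem}. Subject to $4k+z\le\ell$ we have
\begin{equation}\label{maxeq}k^2z\le\ell^3/108,\end{equation}
with equality only at $(k,z)=(\ell/6,\ell/3)$. By Proposition~\ref{costprop} and Lemma~\ref{count}, we may therefore assume that $k\sim\ell/6$ and $z\sim\ell/3$.

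The Fitting subgroup of $G$ is the intersection of the centralisers of the chief factors, so it has bounded index. The odd part of $|G|$ is also bounded. Hence $P=\rO_2(G)$ has bounded index, and all irreducible $\bF_2G$-modules have bounded order. Write $\Phi=\Phi(P)$.

\begin{lem}\label{h2lem}Let $Q$ be a group of order at most $n$ that is an extension of a $2$-group $P_0$ by $G/P$. Suppose that $h^1(Q,\bF_2)$ is bounded, and that the chief factors of $Q$ in $P_0$ consist of $k_0$ copies of $U$, $z_0$ copies of $\bF_2$ and boundedly many others. Then
\[ h^2(Q,\bF_2)\le k_0^2+O(\ell),\qquad h^2(Q,U)\le2k_0z_0+O(\ell), \]
and $h^2(Q,M)=O(\ell^2)$ for every irreducible $\bF_2Q$-module $M$.\end{lem}

\begin{proof}Apply Lemma~\ref{pair} to a chief series through $P_0$. By \eqref{lhs1}, the term for $Y$ is at most $O(1)+\sum_X\mu(X,Y,M)$, where $X$ runs over the factors in $P_0$ above $Y$. When $Y=M=\bF_2$, the term is bounded by hypothesis. The pairs $(X,Y)$ involving an exceptional factor contribute $O(\ell)$. Of the remaining pairs, only $(U,U)$ contributes when $M=\bF_2$, and only $(U,\bF_2)$ and $(\bF_2,U)$ when $M=U$. Each of these contributes $2$.\end{proof}

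\begin{lem}\label{simslem}We may assume the following:
\begin{enumerate}[(i)]
\item $P/\Phi$ contains boundedly many central chief factors, and $\Phi$ contains $O(\sqrt\ell)$ non-central ones;
\item there is $H\unlhd G$ such that $\Phi\le H\le P$, $\Phi(H)=\Phi$ and $d(H)=O(\sqrt\ell)$.
\end{enumerate}\end{lem}

\begin{proof}(i) Let $P/R\cong U^v$ be the largest $G$-quotient of $P$ of this form, and let $u$ be the number of factors $U$ in $R$, so that $k=v+u+O(1)$. By \eqref{lhs1} we have $h^1(G,U)\le2v+O(1)$. For every other irreducible $\bF_2G$-module $L$, the value $h^1(G,L)$ is bounded; it is zero for $L=\bF_2$. By Lemma~\ref{klem} (ii), it follows that $h^1(G,\Hom(U,U))\le2v+O(1)$.

Let $N\le R$ be normal in $G$, and let $z_N$ be the number of central chief factors in $R/N$. Take a chief series through $P$, $R$ and $N$. For a factor $M$ in $N$ and a factor $Y$ in $P$ above it, we estimate $h^1(G_Y,\Hom(Y,M))$. If $Y$ or $M$ is exceptional, it is $O(\ell)$, and there are $O(\ell)$ such pairs. Otherwise, up to a bounded error, it is at most the following:
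\begin{itemize}
\item $2i$, if $Y$ is the $i$-th factor of $P/R$ and $M=\bF_2$;
\item $0$, if $Y$ is in $P/R$ and $M=U$ (by \eqref{lhs1} and Lemma~\ref{klem} (i)), or if $Y=M=\bF_2$;
\item $2v$, if $Y$ is in $R$ and at least one of $Y$ and $M$ is $U$.
\end{itemize}
By Lemma~\ref{pair}, the factors in $N$ therefore have total cost at most
\begin{equation}\label{relcost}(z-z_N)v^2+2v(uz+u^2/2)+O(\ell^2)=k^2z-u^2(z-v)-z_Nv^2+O(\ell^2).\end{equation}
Here $z-v\ge z-k\ge\ell/7$. For $N=\Phi$, there are $2^{O(\ell^2)}$ possibilities for $G/N$. So by Lemma~\ref{count} and \eqref{maxeq} we may assume $u=O(\sqrt\ell)$. Then $v\sim\ell/6$, and we may also assume that $z_\Phi$ is bounded.

(ii) Let $V=P/\Phi$ and $W=\Phi/[\Phi,P]\Phi^2$. Squaring induces a quadratic map $V\to W$ whose values span $W$, so $W^*$ is a space of quadratic forms on $V$. Call a form \emph{small} if it factors through a quotient of $V$ of dimension at most $\sqrt\ell$. Let $W_0^*$ be the span of the small forms in $W^*$, and let $N\le\Phi$ be the preimage of its annihilator. Then $N\unlhd G$.

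There are $2^{O(\ell^{3/2})}$ small forms, and $P/N$ is determined by $V$ and a basis of $W_0^*$. So there are $2^{O(\ell^{5/2})}$ possibilities for $P/N$, and hence for $G/N$. By \eqref{relcost} and Lemma~\ref{count} we may assume $z_N=O(\sqrt\ell)$. Together with (i), this gives $\dim W_0^*=O(\sqrt\ell)$. Choose $\dim W_0^*$ vectors of $V$ such that no non-zero member of $W_0^*$ vanishes on all of them.

Put $h=\lfloor\sqrt\ell/2\rfloor-1$. A form that is not small has a polarisation $b$ of rank at least $2h$. Choose $x_i,x_i'\in V$ independently at random for $1\le i\le10h$. The functionals $b(x_i,\cdot)$ span a space of dimension less than $h$ with probability at most $2^{10h}2^{-9h^2}$, since at least $9h$ of them would then lie in the span of their predecessors. Otherwise they all vanish on all the $x_j'$ with probability at most $2^{-10h^2}$. The sum of these two bounds is less than $2^{-\ell}$, and $|W^*|\le2^\ell$. So for some choice, no member of $W^*\setminus W_0^*$ vanishes on the span of the $x_i$ and $x_i'$.

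Let $H/\Phi$ be the submodule of $V$ generated by all the chosen vectors. It has dimension $O(\sqrt\ell)$, and no non-zero member of $W^*$ vanishes on it. Hence $\Phi(H)[\Phi,P]\Phi^2=\Phi$. Since $\Phi(H)\unlhd P$, this forces $\Phi(H)=\Phi$.\end{proof}

\begin{lem}\label{centrelem}We may assume that $\Phi$ contains boundedly many non-central chief factors, and that $|\Phi:\rC_\Phi(P)|$ is bounded.\end{lem}

\begin{proof}Take $H$ as in Lemma~\ref{simslem}. If $\rC_\Phi(H)\ne\rC_\Phi(P)$, we can decrease $\rC_\Phi(H)$ by adjoining to $H$ an element of $P$ and its conjugates. This increases $d(H)$ by a bounded amount and preserves $\Phi(H)=\Phi$. So we may arrange that
\begin{equation}\label{either}\rC_\Phi(H)=\rC_\Phi(P)\quad\text{or}\quad|\Phi:\rC_\Phi(H)|\ge2^{\sqrt\ell}.\end{equation}
Let $k_1$, $s$ and $u_1$ be the numbers of factors $U$ in $P/H$, $H/\Phi$ and $\Phi$ respectively. Then $s+u_1=O(\sqrt\ell)$ and $k_1\sim\ell/6$. Let $t$ be the number of central chief factors in $\Phi/\rC_\Phi(H)$. We count the groups $G$ with these parameters as extensions of $H$ by $\Gamma=G/H$, in three steps.

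\emph{(i) There are $2^{O(\ell^2)}$ possibilities for $\Gamma$, $H$ and the action of $\Gamma$ on $H/\Phi(H)$.}

For $\Gamma$, this is Lemma~\ref{count} (ii). The action factors through $\Gamma/\rO_2(\Gamma)=G/P$, which has bounded order. It remains to count the groups $H$. Let $G_1$ be generated by $H$ and a transversal of $P$ in $G$. The group $(G_1\cap P)/H$ is elementary abelian with boundedly many generators, so $|G_1:H|$ is bounded. The chief factors of $G$ in $H$ are also chief factors of $G_1$. Since $H/\Phi(H)$ contains boundedly many central ones, $h^1(G_1,\bF_2)$ is bounded.

Thus Lemma~\ref{h2lem} applies to the quotients of $G_1$ by normal subgroups in $H$, with $k_0=O(\sqrt\ell)$. In $G_1$, each central factor in $H$ therefore costs $O(\ell)$, each of the $O(\sqrt\ell)$ factors $U$ costs $O(\ell^{3/2})$, and the rest cost $O(\ell^2)$. By Lemma~\ref{count} there are $2^{O(\ell^2)}$ groups $G_1$, and each has at most $2^{\ell^2}$ subgroups.

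\emph{(ii) Given the data in (i), there are at most $2^{2k_1sz+O(\ell^2)}$ homomorphisms $\Gamma\to\Out(H)$ inducing the given action.}

Let $H_1=H$ and $H_{i+1}=[H_i,H]H_i^2$. An automorphism that is trivial on $H/H_2$ is trivial on every $H_i/H_{i+1}$, so the given action determines all these layers as $\Gamma$-modules. For $i\ge2$, let $I_i$ be the image in $\Out(H)$ of the group of automorphisms that are trivial on $H/H_i$. The map $\alpha\mapsto(x\mapsto x^{-1}\alpha(x))$ exhibits $I_i/I_{i+1}$ as a subquotient of the $\Gamma$-module $L_i=\Hom(H/H_2,H_i/H_{i+1})$.

The homomorphism to $\Out(H)/I_2$ is given, and a homomorphism to $\Out(H)/I_i$ has at most $|\rZ^1(\Gamma,I_i/I_{i+1})|$ lifts to $\Out(H)/I_{i+1}$. So the number we want is at most the product of $|\rZ^1(\Gamma,L)|$ over the composition factors $L$ of $\bigoplus_{i\ge2}L_i$. There are $O(\ell^{3/2})$ of these. At most $sz+O(\ell)$ are isomorphic to $U$, because each central factor in $\Phi$ yields $s$ copies, and each of the $O(\sqrt\ell)$ others yields $O(\sqrt\ell)$. Finally $\dim\rZ^1(\Gamma,U)\le2k_1+O(1)$ by \eqref{lhs1}. For every other irreducible $L$, the group $\rZ^1(\Gamma,L)$ has bounded order, by \eqref{lhs1} and because $\Gamma$ is perfect.

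\emph{(iii) Given the homomorphism in (ii), there are at most $2^{(z-t)k_1^2+O(\ell^2)}$ possibilities for $G$.}

There are at most $|\rH^2(\Gamma,\rZ(H))|$ classes of extensions with a given outer action (\cite{Bro}, IV.6). The module $\rZ(H)$ has at most $z-t$ trivial composition factors, and boundedly many exceptional ones. Since $\Gamma$ has boundedly many central chief factors, Lemma~\ref{h2lem} gives $h^2(\Gamma,\bF_2)\le k_1^2+O(\ell)$ and $h^2(\Gamma,U)=O(\ell)$. The claim follows.

Now $k_1^2+2k_1s\le(k-u_1)^2\le k^2-ku_1$. So the logarithm of the number of groups $G$ is at most
\[ k^2z-kzu_1-k_1^2t+O(\ell^2). \]
By \eqref{maxeq}, we may assume that $u_1$ and $t$ are bounded. Then $|\Phi:\rC_\Phi(H)|$ is bounded, and the first alternative in \eqref{either} holds.\end{proof}

\begin{proof}[Proof of Proposition~\ref{nearprop}]Let $Z=\rC_\Phi(P)$, and let $A$ be the group of elements of $Z$ of order at most $2$. By Lemma~\ref{centrelem}, there are boundedly many elements $g_i\in P$ whose common centraliser in $\Phi$ is $Z$. Let $D_1/Z$ be their centraliser in $P/Z$. It has bounded index, because $(P/Z)'$ has bounded order. Each map $x\mapsto[g_i,x]$ is a homomorphism from $D_1$ to $Z$. So $D_1'$ centralises the $g_i$, and hence $D_1'\le Z$.

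Squaring is now a homomorphism $D_1/Z\to\Phi/Z$, whose kernel $D_2/Z$ has bounded index. For $x,x'\in D_2$ we have $[x,x']^2=[x^2,x']=1$, so $D_2'\le A$. Thus the normal core $D$ of $D_2$ in $G$ has bounded index, and $D/A$ is abelian.

It follows that there are $2^{O(\ell^2)}$ possibilities for $Q=G/A$ together with the $G/P$-module $A$. If $A$ contains $z_A$ central chief factors, then $h^2(Q,A)\le z_Ah^2(Q,\bF_2)+O(\ell^2)$ by Lemmas~\ref{h2lem} and~\ref{centrelem}. We may therefore assume that $z_Ah^2(Q,\bF_2)\ge k^2z-O(\ell^2)$. Since $z_A\le z$ and $h^2(Q,\bF_2)\le k^2+O(\ell)$, this gives
\begin{equation}\label{tight}z_A=z-O(1)\qquad\text{and}\qquad h^2(Q,\bF_2)\ge k^2-O(\ell).\end{equation}
In particular $\Phi/A$ has bounded order. So the elements of order at most $2$ in $D/A$ form a normal subgroup $Y$ of bounded index in $Q$. All but boundedly many composition factors of the module $Y$ are isomorphic to $U$.

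Next we show that $Y$ is nearly semisimple. By \eqref{lhs2} and \eqref{uct},
\[h^2(Q,\bF_2)\le\dim\Hom_Q(\Lambda^2Y,\bF_2)+O(\ell).\]
Let $Y_1=\rad\,Y\cap\soc\,Y$, $Y_2=\rad\,Y/Y_1$, $Y_3=\soc\,Y/Y_1$ and $Y_4=Y/(\rad\,Y+\soc\,Y)$, and let $a_i$ be the multiplicity of $U$ in $Y_i$. Then $\Lambda^2Y$ has a filtration with factors $\Lambda^2Y_i$ and $Y_i\otimes Y_j$ for $i<j$. The invariant functionals on these have dimension at most $a_i^2+O(\ell)$ and $2a_ia_j+O(\ell)$ respectively.

A homomorphism $Y\to Y^*$ maps $\soc\,Y$ into the annihilator of $\rad\,Y$. So every invariant functional on $\Lambda^2Y$ vanishes on the submodule $\rad\,Y\wedge\soc\,Y$. This submodule accounts for the factors $\Lambda^2Y_1$, $Y_1\otimes Y_2$, $Y_1\otimes Y_3$ and $Y_2\otimes Y_3$, and the quotient by it is filtered by the others. Hence
\[ h^2(Q,\bF_2)\le k^2-(a_1+a_2)(a_1+a_3)+O(\ell). \]
Considering the injective hull of $Y$ over $Q/Y$, we see that $\dim\soc\,Y\ge\dim Y/|Q:Y|$, so $a_1+a_3\ge c\ell$. By \eqref{tight}, $a_1+a_2$ is bounded, so $\rad\,Y$ has bounded order. The socle is the common kernel of boundedly many maps $Y\to\rad\,Y$, so it has bounded codimension.

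Thus $Q$ has a normal subgroup $Y_0\cong U^j$ of bounded index. The class of the extension is a $j$-tuple of elements of $\rH^2(Q/Y_0,U)$, which is an $\bF_4$-space of bounded dimension. After changing the decomposition of $Y_0$ by an element of $\GL_j(4)$, all but boundedly many entries are zero. The summands with zero entry form a complemented normal subgroup $U^r$ of bounded index in $Q$. It lies in $P/A$, so it acts trivially on $A$. This gives (i).

The perfect group $G_0$ is generated by its elements $x$ of odd order. For each such $x$, the space $[A,x]$ has bounded dimension, since $A$ has boundedly many non-trivial composition factors. So $[A,G]$ and $A/\rC_A(G)$ have bounded order. Take $A_2$ to be a complement to $\rC_A(G)\cap[A,G]$ in $\rC_A(G)$, and $A_1\ge[A,G]$ to be a complement to $A_2$ in $A$. If all chief factors in $A_1$ are central, then the perfect group $G$ acts trivially on $A$, and so $A_1=1$. This gives (ii). Finally (iii) holds because $r=k-O(1)$ and $\dim A_2=z-O(1)$.\end{proof}

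\section{Central extensions}

Let $G_0$ be a group with an epimorphism onto $K$. Let $E=\bF_4^r$, let $V=U\otimes_{\bF_4}E\cong U^r$, and let $Q=V\rtimes G_0$. The group $\GL(E)$ acts on $Q$, centralising $G_0$. Write $\mcA$ for the space of alternating $\bF_4$-bilinear forms on $E$; it has dimension $r(r-1)$ over $\bF_2$.

\begin{lem}\label{multlem}The space $\rH^2(Q,\bF_2)$ has a $\GL(E)$-invariant filtration with factors $\rH^2(G_0,\bF_2)$, $\rH^1(G_0,V^*)$ and $\mcA$. In particular, $h^2(Q_r,\bF_2)=r^2+r+1$.\end{lem}

\begin{proof}As the extension splits, the first two terms survive in the spectral sequence. The remaining factor is the image of restriction in $\rH^2(V,\bF_2)^K$, the space of invariant quadratic forms on $V$. Such a form vanishes on each summand $U$, since it has a non-trivial zero there and $K$ is transitive on $U\setminus\{0\}$. The invariant bilinear forms on $U$ are $\Tr(\lambda\det)$ with $\lambda\in\bF_4$. So the invariant quadratic forms are
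\[ (u_1,\dots,u_r)\mapsto\sum_{i<j}\Tr\bigl(b_{ij}\det(u_i,u_j)\bigr),\qquad b=(b_{ij})\in\mcA. \]
The polarisation of this form is $\Tr(\det\otimes\,b)$, so the identification with $\mcA$ does not depend on the basis of $E$. The form is $\beta(v,v)$ for an invariant bilinear form $\beta$, so it is the restriction of the class of the cocycle $(vg,v'g')\mapsto\beta(v,gv')$. The last assertion follows from Lemma~\ref{klem} (iii).\end{proof}

The group $Q_r$ has trivial centre, and $V=\rO_2(Q_r)$. Its automorphisms that are trivial on $V$ form the group $\rZ^1(K,V)$. Also $\End_K(U)=\bF_4$, and $\Out(K)$ is generated by the field automorphism. It follows that
\[ \Out(Q_r)=\rH^1(K,V)\rtimes\Gamma\mathrm{L}(E),\qquad|\Out(Q_r)|=2\cdot4^r\,|\GL_r(4)|. \]

\begin{lem}\label{orbitlem}Let $\Delta=\GL(E)$, or let $Q=Q_r$ and $\Delta=\Out(Q_r)$. Suppose $r\le z\le3r$, and let $\Omega$ be the set of $z$-dimensional subspaces of $\rH^2(Q,\bF_2)$. Then $\Delta$ has $(1+o(1))|\Omega|/|\Delta|$ orbits on $\Omega$ as $r\to\infty$, uniformly in $z$ and $G_0$.\end{lem}

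\begin{proof}Let $1\ne g\in\Delta$, with image $\bar g\in\Gamma\mathrm{L}(E)$. Let $\rho$ be the rank of $g-1$ on $\rH^2(Q,\bF_2)$, and let $\nu-1$ be the $\bF_2$-rank of $\bar g-1$ on $E$. There are $2^{O(\nu r)}$ elements $g$ with a given value of $\nu$. By the orbit-counting lemma, it suffices to prove the following two claims for large $r$.

\emph{(i) We have $\rho\ge\epsilon\nu r$ for an absolute constant $\epsilon\in(0,1)$.}

Suppose $\bar g=1$, so that $g$ is given by a cocycle $\delta$ with non-zero class in $\rH^1(K,V)\cong E$. Take a class $\xi$ with image $b\in\mcA$. In the corresponding central extension, twisting by $g$ changes the action of $x\in K$ on the preimage of $V$ by conjugation by $\delta(x)$. So the image of $(g-1)\xi$ in $\rH^1(K,V^*)\cong E^*$ is $b(\delta,\cdot)$. As $b$ varies, these images fill a hyperplane, and $\rho\ge2(r-1)$.

If $\bar g$ is not linear, its fixed space $F$ in $\mcA$ satisfies $F\cap\omega F=0$ for $\omega\in\bF_4\setminus\bF_2$. So $\rho\ge r(r-1)/2$.

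Now let $\bar g\ne1$ be linear, and work over $\bF_4$. Take linearly independent vectors $e_1,\bar ge_1,\dots,e_j,\bar ge_j$ with $j$ maximal. Let $E_0$ be their span, and extend them to a basis of $E$. An invariant $b\in\mcA$ satisfies $b(\bar ge_i,x)=b(e_i,\bar g^{-1}x)$, so the rows of its matrix indexed by the $\bar ge_i$ are determined by those indexed by the $e_i$. Hence
\[ \rho\ge\tbinom j2+j(r-2j)\ge j(r-2)/4. \]
This suffices if $j\ge r/8$, so suppose $j<r/8$. By maximality, $\bar gx\in E_0+\bF_4x$ for all $x\notin E_0$. So for some scalar $\lambda$, the map $\bar g-\lambda$ sends a complement of $E_0$ into $E_0$, and thus has rank at most $4j$. If $\lambda=1$, then $j\ge1$ and $\nu\le8j+1$, and we are done. Otherwise $\lambda^2\ne1$, so every invariant form vanishes on the $\lambda$-eigenspace. This has dimension greater than $r/2$, so $\rho\ge cr^2$.

\emph{(ii) The proportion of members of $\Omega$ fixed by $g$ is at most $2^{-cr\rho}$.}

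Let $D=h^2(Q,\bF_2)\ge r(r-1)$, and choose $v_1,\dots,v_z\in\rH^2(Q,\bF_2)$ independently at random. With probability at least $1/2$ they are linearly independent, and in that event their span $B$ is uniformly distributed in $\Omega$. Put $h=\lfloor\epsilon r/4\rfloor$, and let $B_i$ be the span of $v_1,gv_1,\dots,v_i,gv_i$ for $i\le h$.

We have $\dim B_i=\dim B_{i-1}+2$ unless one of $v_i$, $gv_i$ and $(g-1)v_i$ lies in $B_{i-1}$. Given the earlier vectors, this has probability at most $3\cdot2^{2h-\rho}\le3\cdot2^{-\rho/2}$. So $\dim B_h<3h/2$ with probability at most $2^h(3\cdot2^{-\rho/2})^{h/4}$. On the other hand, if $v_1,\dots,v_h$ are linearly independent and $\dim B_h\ge3h/2$, then a random member of $\Omega$ containing them contains $B_h$ with probability at most $2^{(z-D)h/2}\le2^{-\rho h/4}$. An invariant $B$ must contain $B_h$, so the claim follows.\end{proof}

Suppose $Q$ is perfect. A central extension of $Q$ by $\bF_2^z$ is given by a linear map $(\bF_2^z)^*\to\rH^2(Q,\bF_2)$, and it is perfect exactly when this map is injective. Since $\rZ(Q_r)=1$, the standard groups of type $(r,z)$ therefore correspond to the orbits of $\Out(Q_r)$ on $\Omega$. Lemmas~\ref{multlem} and~\ref{orbitlem}, with the usual formulae for $|\Omega|$ and $|\GL_r(4)|$, now give the following.

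\begin{cor}\label{stdcor}As $r\to\infty$ with $r\le z\le3r$, the number of standard groups of type $(r,z)$ is $(\gamma+o(1))2^{\psi(r,z)}$.\end{cor}

\begin{proof}[Proof of Theorems~\ref{structthm} and~\ref{asympthm} and Corollary~\ref{holtcor}]Writing $r=m/6+\delta$, we have the identity
\begin{equation}\label{psieq}\psi(r,m-4r)=\frac{m^3}{108}-\frac{m^2}9+\delta\Bigl(\frac53-\delta\Bigr)m-(4\delta^3+22\delta^2+6\delta+1).\end{equation}
Let $\Sigma(m)$ be the sum of $2^{\psi(r,m-4r)}$ over the range $r\le m-4r\le3r$. In this range $|\delta|\le m/30$, so $|4\delta^3|\le2\delta^2m/15$. Hence $\Sigma(m)$ is asymptotic to the sum of the terms with $\delta$ nearest to $5/6$. These are the terms with $m+2\le6r\le m+8$. In particular,
\begin{equation}\label{sigmaeq}\log\Sigma(m)=m^3/108-m^2/9+O(m).\end{equation}
By Corollary~\ref{stdcor}, there are $(\gamma+o(1))\Sigma(m)$ standard groups of order $60\cdot2^m$ whose type lies in this range. It remains to show that the other perfect groups of order at most $n$ number $2^{-m^2/36+O(m)}\Sigma(m)$. The standard groups of order $60\cdot2^{m-1}$ supply at least this many, so only an upper bound is needed.

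Since $\ell<m+7$, a negligible class has at most $2^{-25m^2/36+O(m)}\Sigma(m)$ members. So let $G$ be as in Proposition~\ref{nearprop}, with $Q=G/A=U^r\rtimes G_0$. Let $U^j$ be the largest $G_0$-quotient of this form of the kernel of $G_0\to K$. Write $|G_0|=60\cdot16^jb$, where $b$ is a positive integer, and put $r'=r+j$. By \eqref{lhs1} and Lemma~\ref{klem} (iii), we have $h^1(G_0,U)\le2+2j$. So Lemma~\ref{multlem} gives
\[ h^2(Q,\bF_2)\le r(r-1)+(2+2j)r+O(1)=r'^2+r'+O(1). \]
For any irreducible $\bF_2G_0$-module $L$ we have $\dim\Hom_{G_0}(U\otimes U,L)\le2$, by Lemma~\ref{klem} (ii). Hence $h^2(Q,L)\le r^2+O(r)$, by \eqref{lhs2} and \eqref{uct}.

Let $a_1$ be the composition length of $A_1$, and let $a_2=\dim A_2$. There are $\ell^{O(1)}$ choices for $G_0\to K$, the module $A_1$ and the integers $r$ and $a_2$. Given these, $G$ is determined by a class in $\rH^2(Q,A_1)$ and an $a_2$-dimensional subspace of $\rH^2(Q,\bF_2)$. Twisting by $\GL(E)$ does not change the module $A$, so the subspace may be taken from a fixed set of orbit representatives. By Lemma~\ref{orbitlem}, the logarithm of the number of possibilities for $G$ is at most
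\[ a_1r^2+a_2(r'^2+r'-a_2)-2r^2+O(\ell)=\psi(r',a_1+a_2)+O(\ell). \]
So there are at most $2^{O(m)}\Sigma(m')$ possibilities, where $m'=4r'+a_1+a_2$.

Finally, $|G|=60b\cdot2^{4r'+\dim A_1+a_2}\le n$, and $\dim A_1>a_1$ unless $A_1=1$. If $m'\le m-1$, then \eqref{sigmaeq} gives the required bound. Otherwise $m'=m$, $b=1$ and $A_1=1$. In that case $A$ is central, and $Q$ is an extension of $U^{r'}$ by $K$, which splits by Lemma~\ref{klem} (iii). So $G$ is standard of type $(r',a_2)$ and order $60\cdot2^m$, and it is one of the groups already counted.\end{proof}

\end{document}
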